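\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\def\re{\mathbb R}
\def\co{\mathbb C}
\def\one{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title[Semiconvex entire solutions]{Nonquadratic semiconvex entire solutions to the complex Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth nonquadratic entire solutions with quadratic growth are constructed for the complex Monge-Amp\`ere equation in every dimension $n\geq2$. In high dimensions they can be taken semiconvex, with an arbitrarily small constant. Thus the Liouville theorem for convex solutions does not extend to semiconvex ones, in contrast with the real quadratic Hessian equation.
\end{abstract}
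\maketitle

\section{Introduction}

In this note, we show that neither semiconvexity nor quadratic growth forces an entire plurisubharmonic solution of the complex Monge-Amp\`ere equation
\begin{equation}
\det\left(u_{i\bar j}\right)=1\quad\text{in }\co^n \label{CMA}
\end{equation}
to be a quadratic polynomial. Throughout, $D^2u$ is the real Hessian.

Some restriction is needed for a Liouville theorem, since any pluriharmonic function may be added to a solution. A lower bound on $D^2u$ and the bound $|u|\leq C(1+|z|^2)$ are two natural ones, as each leaves only quadratic pluriharmonic functions. Chen-Hu-Sheng \cite{CHS} recently proved that smooth entire solutions with $D^2u\geq0$ are quadratic. Our main result says that in high dimensions, $0$ cannot be replaced by any negative number, even under quadratic growth.

\begin{theorem}\label{semiconvex}
There is $n_0$ such that for every $n\geq n_0$ and $\varepsilon>0$, equation \eqref{CMA} has a real analytic plurisubharmonic entire solution $u$ which is not a quadratic polynomial and satisfies, for some constant $C$,
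\[
D^2u\geq-\varepsilon I\quad\text{and}\quad 0\leq u\leq C|z|^2 .
\]
\end{theorem}

For quadratic growth alone, there are explicit examples in all dimensions but one.

\begin{theorem}\label{growth}
For every $n\geq2$ and $\varepsilon>0$, equation \eqref{CMA} has a real analytic plurisubharmonic entire solution $u$ which is not a quadratic polynomial and satisfies
\[
0\leq u\leq(1+\varepsilon)|z|^2 .
\]
\end{theorem}

Here too $\varepsilon=0$ is impossible, by the strong maximum principle at the origin. A solution of \eqref{CMA} on $\co^k$, viewed as a function on $\co^n$, solves $\sigma_k(u_{i\bar j})=1$. So rigidity under quadratic growth fails for all complex Hessian equations with $2\leq k\leq n$, and rigidity under semiconvexity fails for $n_0\leq k\leq n$. Our $n_0$ is large, and we do not decide the semiconvex problem for $2\leq n<n_0$.

Besides the convex case, entire solutions of \eqref{CMA} are known to be quadratic when $u=|z|^2+o(|z|^2)$, by Y. Wang \cite{W2}, and when $u$ is comparable to $1+|z|^2$ and the metric $u_{i\bar j}$ is complete, by Li-Sheng \cite{LS}. Hu-Sheng \cite{HS} have now shown that a positive quadratic lower bound suffices. Our solutions grow only logarithmically along certain complex lines. The nonflat solution of LeBrun \cite{LB} has quartic growth.

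The real equation $\sigma_2(D^2u)=1$ behaves differently. Quadratic growth implies rigidity in $\re^3$ by Warren-Yuan \cite{WY}. In all dimensions, almost convex entire solutions are quadratic by Chang-Yuan \cite{CY}, and semiconvex ones by Shankar-Yuan \cite{SY}. Qiu-Yan-Zhou-Zhu \cite{QYZZ} extended the last result to $\sigma_k/\sigma_l=1$ with $k-l\leq2$.

The idea behind Theorem \ref{semiconvex} is taken from Ogden-Yuan \cite{OY}. To control the smallest Hessian eigenvalue of a saddle solution, they write its gradient graph over new axes, by a rotation or a Legendre transformation, so that the new potential solves a concave equation. The lower bound then becomes a maximum principle for pure second derivatives of that potential. They use this for constant rank and rigidity theorems, and we use it to build a counterexample. We split $z\in\co^{3m}$ into three blocks $Z_j\in\co^m$ and take the Legendre transform $w$ in the variables $\log|Z_j|^2$. The domain of $w$ is an octant when $u=|z|^2$. We prescribe a smaller polyhedron instead, and bound $D^2w$ from above by an explicit barrier.

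The polyhedron is suggested by $|z_1z_2|+|z_2z_3|+|z_3z_1|$, which is semiconvex and has constant complex Hessian determinant off the coordinate hyperplanes. For $m=1$ it is the moment polyhedron of a crepant resolution of $\co^3/\mathbb Z_2^2$, on which Joyce \cite{J} constructed Ricci-flat metrics. We do not use these metrics. We take $m$ large, because the linearized equation then has a drift of size $m$, while the errors of the barrier are independent of $m$. The auxiliary estimates adapt Pogorelov's computation \cite{P} and the usual Schwarz lemma argument; see Klartag \cite{K} for related Hessian bounds.

In $\co^2$, rotating only one pair of axes turns the equation into Laplace's equation. This is the Gibbons-Hawking ansatz \cite{GH}, and Theorem \ref{growth} comes from three collinear poles. What we add is that the potential in the chart around the middle pole is entire and grows quadratically.

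The appendix constructs the approximate solutions used in Section 2. It relies on the existence theorems of Wang-Zhu \cite{WZ}, Legendre \cite{Le}, and Cordero-Erausquin and Klartag \cite{CK}.

\section{Proof of Theorem \ref{semiconvex}}

Write $z=(Z_1,Z_2,Z_3)\in(\co^m)^3$, $r_j=|Z_j|$, and $t_j=\log r_j^2$. Let $u=\varphi(t)$ and $x=D\varphi(t)$. In a suitable unitary frame, $(u_{i\bar j})$ consists of the $3\times3$ block $\varphi_{ij}/(r_ir_j)$ and the eigenvalues $x_j/r_j^2$, each repeated $m-1$ times. For the Legendre transform $w(x)=x\cdot t-\varphi$, equation \eqref{CMA} therefore reads
\begin{equation}
\log\det D^2w=(m-1)\sum_j\log x_j-m\sum_jw_j. \label{dual}
\end{equation}
Let $\one=(1,1,1)$, $S=x_1+x_2+x_3$, and $y_j=1+S-2x_j$. We solve \eqref{dual} on
\[
P=\{x\in\re^3:\ x_j>0,\ y_j>0,\ j=1,2,3\}.
\]
Sums over $\ell$ run over the six functions $x_j,y_j$. The solution will be a limit, as $a,b\to0$, of solutions to
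\begin{equation}
\log\det D^2w=(m-1)\sum_j\log x_j-m\sum_jw_j+b\varphi-aS+\mathrm{const}, \label{soliton}
\end{equation}
where $\varphi=x\cdot Dw-w$. Put $W=D^2w$ and $H=W^{-1}$. We write $\|\xi\|^2=H(\xi,\xi)$ for covectors and $\|A\|^2=\tr(HAHA)$ for symmetric matrices. The following lemma is proved in the appendix.

\begin{lemma}\label{approx}
Let $m$ be large. For each small $a>0$ there are $b\in[a,1]$, with $b/a\to1$ as $a\to0$, and a smooth solution $w$ of \eqref{soliton} on $P$, symmetric in $x_1,x_2,x_3$, such that $W>0$ and
\begin{gather}
\|Dx_j\|^2\leq x_j,\qquad \|Dy_j\|^2\leq(m+b)y_j, \label{upper}\\
W(e,e)\leq\frac{10}{y_j-2}\quad\text{for }e=\one-e_j,\text{ wherever }y_j>2, \label{edge}\\
W(v,v)\leq C(m,a)(1+S)^{11}\sum_\ell\frac{(\partial_v\ell)^2}{\ell}\quad\text{for all }v\in\re^3. \label{crude}
\end{gather}
\end{lemma}

The first bound in \eqref{upper} also gives estimates free of $m$:
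\begin{equation}
\|DS\|^2\leq3S,\qquad\|Dy_j\|^2\leq3S. \label{free}
\end{equation}

We record some identities, valid for any solution of \eqref{soliton} with $W>0$. Let
\[
L=H^{ij}\partial_{ij}+d\cdot D,\quad d=m\one-bx,\quad J(v)=\sum_j\frac{v_j^2}{x_j^2},\quad W_v=\sum_kv_k\partial_kW.
\]
Differentiating \eqref{soliton} once and twice gives, for constant $v$,
\begin{gather}
Lw_j=\frac{m-1}{x_j}-a, \label{first}\\
L[W(v,v)]=\|W_v\|^2+bW(v,v)-(m-1)J(v). \label{second}
\end{gather}
We also have $Lx_j=m-bx_j$, $Ly_j=m+b-by_j$, and $L\varphi=3+\sum x_jLw_j=3m-aS$. For a smooth function $f$ and $v=HDf$,
\begin{equation}
L\|Df\|^2=\|D^2f\|^2+\|D^2f-W_v\|^2+b\|Df\|^2+(m-1)J(v)+2v\cdot DLf. \label{bochner}
\end{equation}
To check \eqref{bochner}, take linear coordinates with $W=I$ at the point, and expand $L(H^{ij}f_if_j)$ using \eqref{second} and
\[
\partial_kH^{ij}=-w_{ijk},\quad LH^{ij}=2w_{ikl}w_{jkl}-Lw_{ij},\quad Lf_i=(Lf)_i+w_{ikl}f_{kl}+bf_i.
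\]

Now we state the main estimate. Fix $\delta=10^{-3}$. For $(\lambda,p)\in\re\times\re^3$, let
\[
v=\lambda x+p,\qquad\sigma=p\cdot\one,\qquad\nu_j=\sigma-2p_j-\lambda,
\]
so that $\partial_vy_j=\lambda y_j+\nu_j$. The barrier is the positive definite quadratic form
\[
B(x;\lambda,p)=(1+\delta)\sum_j\frac{p_j^2}{x_j}+\delta\sum_j\frac{\lambda^2+\sigma^2}{1+x_j}+\delta\sum_j\frac{\nu_j^2}{y_j}.
\]

\begin{lemma}\label{main}
There is an absolute constant $m_0$ such that for $m\geq m_0$, the solutions in Lemma \ref{approx} satisfy, for all $x\in P$ and all $(\lambda,p)$,
\[
W(v,v)\leq\lambda^2S+\frac{2a}{b}\lambda\sigma+B(x;\lambda,p).
\]
\end{lemma}

The term $\lambda^2S$ has coefficient exactly $1$. Semiconvexity will leave no room for a larger one.

\begin{proof}
Step 1: Two subsolutions.

For fixed $(\lambda,p)$ let $f=\lambda(\varphi-\frac abS)+p\cdot Dw$. Then
\[
Df=Wv-\frac ab\lambda\one,\qquad D^2f=W_v+\lambda W,\qquad Lf=\mathrm{const}+(m-1)\sum_j\frac{p_j}{x_j}.
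\]
Consider the two quadratic forms in $(\lambda,p)$
\[
X_1=\|Df\|^2,\qquad X_2=W(v,v)-\lambda^2S-\frac{2a}{b}\lambda\sigma.
\]
We will bound both by $B$. Each of them satisfies
\begin{gather}
X(\lambda,p+q)=X(\lambda,p)+2q\cdot Df+W(q,q), \label{polar}\\
LX\geq\|D^2f\|^2+bX-(m-1)J(p). \label{sub}
\end{gather}
Identity \eqref{polar} is immediate. For $X_1$, inequality \eqref{sub} follows from \eqref{bochner} by completing the square in the last two terms. For $X_2$, since $Dv=\lambda I$, we get from \eqref{second} and then \eqref{first}
\begin{align*}
L[W(v,v)]&=\|W_v\|^2+bW(v,v)-(m-1)J(v)\\
&\qquad+4\lambda\tr(HW_v)+6\lambda^2+2\lambda W(v,d)\\
&=\|D^2f\|^2+bW(v,v)-(m-1)J(p)+3m\lambda^2-2a\lambda(\lambda S+\sigma).
\end{align*}
Thus $LX_2$ exceeds the right side of \eqref{sub} by $2(b-a)\lambda^2S\geq0$.

Step 2: The inequality at a touching point.

In this step, $C'$ denotes constants depending only on $m$ and $a$. By \eqref{crude} and \eqref{free}, $X_i\leq C'(1+S)^{13}B$. By \eqref{upper}, $L\log\ell\geq-b$, so $U=\sum_\ell(\ell-\log\ell)\geq6$ satisfies $LU\leq C'$. The function $V=S+\log U$ tends to infinity at $\partial P$ and at infinity, and
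\begin{equation}
LV+\frac b{12}\|DV\|^2\leq C'-\frac b2S. \label{lyap}
\end{equation}

Suppose $\max(X_1,X_2)>B$ somewhere. Then for small $\eta>0$, the function $e^{-\eta V}\max(X_1,X_2)/B$ attains a maximum larger than $1$, at some $\bar x\in P$ and $(\lambda,p)\neq0$. Let $X$ be the form realizing it. At this point $X=\Lambda B$ with $\Lambda>1$, and by \eqref{polar},
\begin{equation}
\|Df\|^2\leq\Lambda B,\qquad 2Df=\Lambda D_pB. \label{critical}
\end{equation}

Let $Q$ be a $3\times3$ matrix with $\tr Q^2\geq0$, to be chosen. Let $\tilde X(x)$ and $\tilde B(x)$ be the values of $X$ and $B$ at $(x;\lambda,p+Q(x-\bar x))$. All computations below are at $\bar x$. In coordinates with $W=I$, the symmetric matrix $N=D^2f$ satisfies $|N|^2+4\langle N,Q\rangle+2|Q|^2\geq-2\tr Q^2$. Hence \eqref{polar} and \eqref{sub} give
\begin{equation}
L\tilde X\geq bX-(m-1)J(p)-2\tr Q^2+2Df\cdot Qd. \label{left}
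\end{equation}

Write $\tilde B=\sum_kc_k\alpha_k^2/\ell_k$. Here $c_k\in\{\delta,1+\delta\}$, each $\alpha_k$ is one of $p_j,\lambda,\sigma,\nu_j$, now an affine function of $x$, and each $\ell_k$ is one of $x_j,1+x_j,y_j$. Set
\[
\rho_k=\frac{\alpha_k}{\ell_k},\qquad G=\sum_kc_k\rho_k^2>0,\qquad E=\sum_kc_k\frac{\|D\alpha_k-\rho_kD\ell_k\|^2}{\ell_k}.
\]
Since $L\ell_k\geq m-b\ell_k$, we have
\begin{equation}
L\tilde B\leq bB-mG+2E+D_pB\cdot Qd. \label{right}
\end{equation}
By Cauchy-Schwarz and \eqref{upper}, $\|D\tilde B\|^2\leq C'B(E+G)$. Also $B\leq(1+S)G$. Together with \eqref{lyap}, these imply for $\eta\leq b/24$ that
\begin{align*}
e^{-\eta V}L(e^{\eta V}\tilde B)-L\tilde B&\leq\eta\left[\Big(LV+\frac b{12}\|DV\|^2\Big)B+C'\frac{\|D\tilde B\|^2}{B}\right]\\
&\leq\eta C'(E+G).
\end{align*}
We take $\eta$ so small that $\eta C'\leq1$.

The function $\tilde X-\Lambda e^{\eta(V-V(\bar x))}\tilde B$ has a maximum at $\bar x$. When we compare \eqref{left} with \eqref{right}, the terms $bX$ and $\Lambda bB$ cancel, and so do the terms containing $Qd$, by \eqref{critical}. Using $\Lambda>1$ and $(1+\delta)J(p)\leq G$, we obtain
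\begin{equation}
(m-1)\frac{\delta}{1+\delta}G\leq2\tr Q^2+3E. \label{touch}
\end{equation}

Step 3: The choice of $Q$.

In this step, $C$ denotes absolute constants. We find $Q$ with $\tr Q^2+E\leq CG$, which contradicts \eqref{touch} for large $m$. Order the coordinates so that $x_1\geq x_2\geq x_3$. Then
\[
y_1\leq1+x_3\leq y_2\leq y_3,\qquad y_3\geq1+S/3.
\]
Let $\tau_j=\nu_j/y_j$, so $\tau_j^2\leq CG$.

If $S<6$ and $y_1\geq1/2$, take $Q=0$. By \eqref{upper} and \eqref{free}, $\|D\ell_k\|^2\leq C\ell_k$ for all $k$, so $E\leq CG$.

Otherwise take $Q=\tau_1\,q\otimes Dy_1$, where $q$ is a vector with $q\cdot Dy_1=1$. Then $\tr Q^2=\tau_1^2\leq CG$, and the $y_1$ term of $E$ vanishes.

If $S<6$ and $y_1<1/2$, then $x_1>1/2$, and we take $q=-e_1$. Every other term of $E$ has $\|D\ell_k\|^2\leq C\ell_k$. Those with $D\alpha_k\neq0$ have $\ell_k\geq1/2$ and $\|D\alpha_k\|^2\leq C\tau_1^2$. Again $E\leq CG$.

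If $S\geq6$, then $y_1>0$ gives $x_1\geq x_2\geq S/5$, and we take $q=(e_2-e_1)/2$. Only $p_1,p_2,\nu_1,\nu_2$ vary with $x$. By \eqref{upper} and \eqref{free}, all terms of $E$ are at most $CG$, except possibly
\begin{equation}
\frac{\delta}{y_2}\|\tau_1Dy_1+\tau_2Dy_2\|^2. \label{last}
\end{equation}
This is where we need $X_1$. The second relation in \eqref{critical} says that
\[
\zeta:=\frac{Df}{\Lambda}-(1+\delta)\sum_j\frac{p_j}{x_j}Dx_j-\delta\tau_3Dy_3=\beta\,DS+\delta(\tau_1Dy_1+\tau_2Dy_2)
\]
for some number $\beta$. The first relation, with \eqref{upper} and \eqref{free}, gives $\|\zeta\|^2\leq CB$. The vector $e=e_1+e_2$ annihilates $Dy_1$ and $Dy_2$, so by \eqref{edge},
\[
4\beta^2=(\zeta\cdot e)^2\leq\|\zeta\|^2W(e,e)\leq CB/S.
\]
Thus $\|\beta DS\|^2\leq CB$, and \eqref{last} is at most $CB/y_2$.

It remains to see that $B\leq Cy_2G$. We have
\[
\lambda^2+|p|^2\leq C(\lambda^2+\sigma^2+\nu_1^2+\nu_2^2)\leq Cy_2^2G.
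\]
This bounds the terms of $B$ with $\ell_k\geq y_2$. Each remaining term equals $c_k\rho_k^2\ell_k\leq y_2G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{semiconvex}]
Fix $m\geq m_0$. Constants may now depend on $m$.

Step 1: The Legendre transform is entire.

Subtracting an affine function from $w$ changes only the constant in \eqref{soliton}, so we normalize $w(\one)=0$ and $Dw(\one)=0$. By \eqref{upper} and Lemma \ref{main} with $\lambda=0$, both $W$ and $H$ are locally bounded in $P$, uniformly in $a$. By the Evans-Krylov and Schauder estimates, a subsequence converges smoothly on compact sets as $a\to0$. After adding a multiple of $S$, the limit $w$ is a symmetric solution of \eqref{dual} with
\begin{gather}
H^{jj}\leq x_j,\qquad W\geq\frac{D\ell\otimes D\ell}{m\ell}\quad\text{for each }\ell, \label{lower}\\
W(\lambda x+p,\lambda x+p)\leq\lambda^2S+2\lambda\sigma+B. \label{key}
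\end{gather}
Integrating \eqref{lower} along a segment gives
\[
(Dw(x)-Dw(\one))\cdot(x-\one)\geq\frac1m(\ell(x)-\ell(\one))\log\frac{\ell(x)}{\ell(\one)}.
\]
So $Dw:P\to\re^3$ is proper, hence a diffeomorphism. The Legendre transform $\varphi(t)$ of $w$ is then smooth on $\re^3$, increasing in each variable, and $D^2\varphi=H$. By symmetry and convexity, the $x_j$ and the $t_j$ are ordered in the same way. The function $u=\varphi(t)$ is a strictly plurisubharmonic solution of \eqref{CMA} on $\Omega=\{r_1r_2r_3>0\}$, and \eqref{dual} can be written as
\begin{equation}
\prod_j\left(x_j/r_j^2\right)^m=x_1x_2x_3\det W. \label{product}
\end{equation}

On the diagonal $x_1=x_2=x_3$, the right side is bounded by \eqref{key}, so $x_j\leq Ce^{t_j}$ there. Hence $\varphi(s\one)$ has a finite limit as $s\to-\infty$, which we normalize to be $0$, and $\varphi(s\one)\leq Ce^s$. By monotonicity and convexity, everywhere in $\Omega$,
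\begin{equation}
0<u\leq C|z|^2,\qquad x_j\leq\varphi(t+e_j)-\varphi(t)\leq C|z|^2. \label{quadratic}
\end{equation}

Step 2: Semiconvexity.

Suppose $r_1$, and hence $x_1$, is the largest of the three. We claim that for any $v_2,v_3$ there is $v_1$ such that
\begin{equation}
|v_1|\leq|v_2|+|v_3|,\qquad W(v,v)\leq2A,\quad\text{where }A=\frac{v_2^2}{x_2}+\frac{v_3^2}{x_3}. \label{claim}
\end{equation}
Let $s=x_2+x_3$. Note that $x_1-1<s$, $y_2\geq1+x_3$, $y_3\geq1+x_2$, and $(|v_2|+|v_3|)^2\leq sA$.

Case $x_1\geq2$: Take $\lambda=(v_2+v_3)/s$, $k=v_2-\lambda x_2$, and $p=(-\lambda,k,-k)$. Then $v=\lambda x+p$ has the given last two entries, and $v_1=\lambda(x_1-1)$. With $h=1/x_2+1/x_3$, we have $A=\lambda^2s+k^2h$. Since $\sigma=-\lambda$, $\nu_1=0$, and $\nu_{2,3}=-2\lambda\mp2k$,
\[
B\leq\left(\tfrac12+23\delta\right)\lambda^2+(1+9\delta)k^2h\leq\lambda^2+2k^2h.
\]
By \eqref{key}, $W(v,v)\leq\lambda^2(S-1)+2k^2h\leq2A$.

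Case $x_1<2$, $y_1\geq1/2$: Take $\lambda=0$ and $v_1=0$. As $s<4$, \eqref{key} gives $W(v,v)\leq(1+29\delta)A$.

Case $x_1<2$, $y_1<1/2$: Take $\lambda=0$ and $v_1=v_2+v_3$, so $\nu_1=0$. Here $s<x_1-\frac12<\frac34x_1$, and \eqref{key} gives $W(v,v)\leq\left[\frac74(1+\delta)+24\delta\right]A$. This proves \eqref{claim}.

Given $\xi\in\re^3$, apply \eqref{claim} with $v_j=x_j\xi_j/2$ for $j=2,3$. From $H(\xi,\xi)\geq2\xi\cdot v-W(v,v)$ we get
\[
2H(\xi,\xi)\geq x_2\xi_2^2+x_3\xi_3^2-2|\xi_1|\left(x_2|\xi_2|+x_3|\xi_3|\right).
\]
As a function of $(r_1,r_2,r_3)$, $u$ has first derivatives $2x_j/r_j$. Its second derivative in a direction $\gamma$ is, with $\xi_j=\gamma_j/r_j$,
\begin{equation}
4H(\xi,\xi)-2\sum_jx_j\xi_j^2\geq-\frac{2x_1}{r_1^2}\gamma_1^2-4\sum_{j=2,3}\frac{x_j}{r_1r_j}|\gamma_1\gamma_j|. \label{radial}
\end{equation}
In particular, for $j=2,3$, $u$ is convex in $r_j$ as long as $r_j\leq r_1$. So $x_j/r_j$ is at most its value at $r_j=r_1$, and \eqref{quadratic} yields $x_j\leq Cr_1r_j$ for all $j$. The right side of \eqref{radial} is then at least $-K|\gamma|^2$ for a constant $K>0$. The other eigenvalues of $D^2u$ are $2x_j/r_j^2>0$.

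Thus $D^2u\geq-KI$ and $|Du|\leq C|z|$ in $\Omega$. Since almost every segment lies in $\Omega$, the function $u$ extends continuously to $\co^{3m}$, with $u+K|z|^2/2$ convex.

Step 3: Smoothness across $\{Z_j=0\}$.

We bound $x_j/r_j^2$ on $\Omega\cap\{|z|\leq M\}$. Integrating \eqref{lower} along the segment from $0$ to $x$ and using $\varphi>0$,
\[
u\geq\int_0^1s\,W(sx)(x,x)\,ds\geq\frac1m\left(y_j-1-\log y_j\right).
\]
So on this set $y_j\geq c(M)>0$, and $x$ is bounded. By \eqref{key}, $w_{jj}\leq C(M)/x_j$, so both sides of \eqref{product} are bounded above. It now suffices to bound each $x_j/r_j^2$ from below.

On a bounded convex subset of $P$, both $w$ and $C\sum_\ell\ell\log\ell-w$ are convex for large $C$, by \eqref{key}. So $w$ is bounded there. Consequently, if $\max_ix_i\leq1/2$, then
\[
t_j\leq4\left[w(x+e_j/4)-w(x)\right]\leq T
\]
for a constant $T$. Fix $M'>\max(M,e^{T/2})$ and increase $r_j$ to $M'$, keeping the other two radii fixed. At the end, $x_j=\max_ix_i>1/2$. Along the way $x_j/r_j^2$ does not increase, because $H^{jj}\leq x_j$. Hence initially $x_j/r_j^2\geq1/(2M'^2)$.

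It follows that $\Delta u\leq4m\sum x_j/r_j^2$ is bounded on bounded subsets of $\Omega$. With Step 2, $u\in C^{1,1}_{loc}(\co^{3m})$, and \eqref{CMA} holds almost everywhere. A plurisubharmonic solution of $\det(u_{i\bar j})=1$ with locally bounded Laplacian is $C^{2,\alpha}$ \cite{W1}, hence real analytic.

Step 4: Conclusion.

By \eqref{quadratic}, the $U(m)^3$ invariance, and the symmetry among the blocks, the only quadratic solution $u$ could be is $|z|^2$. But then $D\varphi(\re^3)$ would be the whole octant rather than $P$. Finally, for $n\geq n_0=3m+1$ and $\kappa=\varepsilon/K$, the function
\[
\kappa\,u(z_1,\dots,z_{3m})+\kappa^{-3m}|z_{3m+1}|^2+\sum_{i>3m+1}|z_i|^2
\]
has all the required properties.
\end{proof}

\section{Proof of Theorem \ref{growth}}

\begin{proof}[Proof of Theorem \ref{growth}]
It is enough to treat $n=2$ and then add $\sum_{i>2}|z_i|^2$. For $z_1z_2\neq0$, let
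\[
s=\log|z_1z_2|,\qquad\tau=\log|z_1/z_2|,\qquad\rho=2e^s.
\]
For $u=u(s,\tau)$, equation \eqref{CMA} becomes $u_{ss}u_{\tau\tau}-u_{s\tau}^2=\rho^2$. Let $h(\rho,\zeta)$ be the Legendre transform of $u$ in $\tau$ alone. Since $h_{\zeta\zeta}=1/u_{\tau\tau}$ and $h_{ss}=-u_{ss}+u_{s\tau}^2/u_{\tau\tau}$, the equation turns into
\begin{equation}
(\rho\partial_\rho)^2h+\rho^2h_{\zeta\zeta}=0. \label{laplace}
\end{equation}
The solution $|z|^2=\rho\cosh\tau$ corresponds to
\[
h_0(\rho,\zeta)=\zeta\arsinh(\zeta/\rho)-\sqrt{\rho^2+\zeta^2}.
\]
With $\mu=\varepsilon/2$, we take $h=h_0+\mu k$, where
\[
k(\rho,\zeta)=h_0(\rho,\zeta-1)+h_0(\rho,\zeta+1)+2\log(\rho/2)+2.
\]
Then $h$ solves \eqref{laplace}, $h_{\zeta\zeta}>0$, and $h_\zeta(\rho,\cdot)$ maps onto $\re$. So
\[
u=\max_{\zeta\in\re}\left[\zeta\tau-h(\rho,\zeta)\right]
\]
is a real analytic, strictly plurisubharmonic solution of \eqref{CMA} on $\{z_1z_2\neq0\}$.

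The function $k$ is convex and even in $\zeta$, so its minimum in $\zeta$ is
\[
k(\rho,0)=2\log\frac{1+\sqrt{1+\rho^2}}{2}-2\left(\sqrt{1+\rho^2}-1\right)\in[-2\rho,0].
\]
Testing with $\zeta=0$ for the lower bound, we get
\[
0\leq u\leq|z|^2+2\mu\rho\leq(1+\varepsilon)|z|^2.
\]

Next we extend $u$ across the axes. Put
\[
R_\pm=\sqrt{\rho^2+(1\pm\zeta)^2},\qquad A_\pm=R_\pm+1\pm\zeta,\qquad F=(A_-/A_+)^\mu.
\]
The condition $\tau=h_\zeta$ for the maximizer reads $\arsinh(\zeta/\rho)=\tau+\log F$, that is,
\begin{equation}
\zeta=|z_1|^2F-|z_2|^2F^{-1}. \label{implicit}
\end{equation}
Substituting into $u=\zeta h_\zeta-h$ gives
\begin{equation}
u=|z_1|^2F+|z_2|^2F^{-1}+\mu\left(R_++R_--2-\log\frac{A_+A_-}{4}\right). \label{explicit}
\end{equation}
Near $\{\rho=0,\ |\zeta|<1\}$, the functions $R_\pm$, $A_\pm$, and $F$ are positive and analytic in $(\rho^2,\zeta)$, and
\[
\partial_\zeta\log F=-\mu\left(R_+^{-1}+R_-^{-1}\right)<0.
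\]
At $\rho=0$, $F=\left[(1-\zeta)/(1+\zeta)\right]^\mu$ decreases from $\infty$ to $0$ on $(-1,1)$. So at each point of the axes, \eqref{implicit} has a simple root in $(-1,1)$. By the implicit function theorem, this root continues analytically in $z$. Off the axes it agrees with the maximizer, which is the only root there. Thus \eqref{explicit} is real analytic on $\co^2$, and solves \eqref{CMA} by continuity.

On $\{z_2=0\}$ we have $u=\zeta-\mu\log(1-\zeta^2)$, with $|z_1|^2=\zeta\left[(1+\zeta)/(1-\zeta)\right]^\mu$. Hence $u(z_1,0)=\log|z_1|^2+O(1)$ at infinity, and $u$ is not a polynomial.
\end{proof}

\section{Appendix}

In this section we prove Lemma \ref{approx}. We use two known results.

\smallskip
\noindent(I) \cite{CK} A finite measure on $\re^N$ with bounded support and barycenter $0$, not supported in a hyperplane, is the image of $e^{-\psi}ds$ under $D\psi$ for a convex $\psi:\re^N\to\re$. This $\psi$ is unique up to translations in $s$.

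\smallskip
\noindent(II) \cite{WZ}, extended to all simple polytopes in \cite{Le}. Let $\Delta\subset\re^N$ be a compact simple polytope, defined by one affine inequality $l_k\geq0$ for each facet. Let $A$ be a linear function, and $\xi_0$ the barycenter of $e^{-A}d\xi$ on $\Delta$. Then the soliton equation
\[
\log\det D^2g=(\xi-\xi_0)\cdot Dg-g-A
\]
has a smooth convex solution in the interior satisfying Guillemin's boundary conditions. In particular, $Dg$ is a diffeomorphism onto $\re^N$, and $D^2g$ lies between two positive multiples of $\sum_kDl_k\otimes Dl_k/l_k$.

\begin{proof}[Proof of Lemma \ref{approx}]
Step 1: Solutions on truncated polyhedra.

For large $R$, let $\ell_0=1-S/R$ and $P_R=P\cap\{\ell_0>0\}$. Let
\[
d\mu_R=e^{-aS}(x_1x_2x_3)^{m-1}dx\quad\text{on }P_R,
\]
and define $b$ so that the barycenter of $\mu_R$ is $(m/b)\one$. The divergence theorem for the field $x$ gives $\int(3m-aS)\,d\mu_R\geq0$, that is, $b\geq a$. Equality would hold on a cone, and $aP$ converges to a cone as $a\to0$. Hence $b/a\to1$ as first $R\to\infty$ and then $a\to0$. We fix $a$ small and take $R$ large, so that $b\leq1$.

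By (I), there is a convex $\varphi$ on $\re^3$ such that $D\varphi$ carries $e^{-\psi}dt$ to $\mu_R$, where $\psi=b\varphi-m\sum t_j$. To find its boundary behavior, we lift it to $\re^{3m}$. Let
\[
\Delta=\Big\{(\xi_{ji}):\ \xi_{ji}\geq0,\ x\in\overline{P_R}\text{ for }x_j=\sum_{i=1}^m\xi_{ji}\Big\}.
\]
This polytope is simple. Indeed, at most one $y_j$ vanishes at any point, and if $y_j$ or $\ell_0$ vanishes, then $\xi\neq0$. If $y_1=\ell_0=0$, then $x_1>0$ and $x_2+x_3>0$. In each case the active constraints have independent gradients.

Put $\Phi(s)=\varphi(t)$ with $t_j=\log\sum_ie^{s_{ji}}$, which is convex. Its gradient is $\xi_{ji}=x_j\theta_{ji}$, where $\theta_{ji}=e^{s_{ji}-t_j}$. Since
\[
e^{\sum s_{ji}}ds=e^{m\sum t_j}dt\,d\theta,\qquad d\xi=(x_1x_2x_3)^{m-1}dx\,d\theta,
\]
the map $D\Phi$ carries $e^{\sum s_{ji}-b\Phi}ds$ to $e^{-aS}d\xi$ on $\Delta$. All coordinates of the barycenter of this measure equal $1/b$. Up to an additive constant, the Legendre transform of $g/b$ has the same property, with $g$ from (II) and $A=aS$. By the uniqueness in (I), $\Phi^*-g/b$ is affine.

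On the subspace $\xi_{ji}=x_j/m$ we have $\Phi^*=\varphi^*(x)-S\log m$. Therefore $w=\varphi^*$ is smooth in $P_R$, and
\begin{equation}
C_R^{-1}W\leq\sum_\ell\frac{D\ell\otimes D\ell}{\ell}+\frac{D\ell_0\otimes D\ell_0}{\ell_0}\leq C_RW. \label{guillemin}
\end{equation}
It solves \eqref{soliton} by the change of variables formula. After a translation in $t$ it is symmetric, again by uniqueness. As a function on $P_R$, $\psi$ tends to infinity at the boundary, and $L\psi\leq3m(a+b)$ by \eqref{first}.

Step 2: Proof of \eqref{upper}.

Each of the seven affine functions satisfies $L\ell=c_\ell-b\ell$. Here $c_\ell$ is $m$ for $x_j$, $m+b$ for $y_j$, and $b-3m/R>0$ for $\ell_0$. Let $q=\|D\ell\|^2$ and $v=HD\ell$. Then $Dq=-W_vv$, so $\|Dq\|^2\leq\|W_v\|^2q$. By \eqref{bochner}, $L\log q\geq-b+(m-1)J(v)/q$. Hence
\[
L\log\frac q\ell\geq\frac1\ell\left(\frac q\ell-c_\ell\right)+(m-1)\frac{J(v)}{q}.
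\]
For $\ell=x_j$ we have $v_j=q$, so the right side is at least $\frac m\ell\left(\frac q\ell-1\right)$.

By \eqref{guillemin}, $q/\ell$ is bounded, so $\log(q/\ell)-\eta\psi$ has an interior maximum for each $\eta>0$. Evaluating there and letting $\eta\to0$, we get $q\leq c_\ell\ell$ in general, and $q\leq x_j$ for $\ell=x_j$. This proves \eqref{upper} on $P_R$, and gives
\begin{equation}
L\log\ell\geq-b,\qquad L\log x_j\geq\frac{m-1}{x_j}-b. \label{logs}
\end{equation}

Step 3: Proof of \eqref{edge}.

Take $j=3$, $e=e_1+e_2$, and $\Gamma=W(e,e)$. In an orthonormal frame for $W$ whose first vector is parallel to $e$, one sees that
\[
\|W_e\|^2\geq\frac{2\|D\Gamma\|^2}{\Gamma}-\frac{(\partial_e\Gamma)^2}{\Gamma^2}.
\]
So by \eqref{second}, $\Theta=1/\Gamma$ satisfies
\begin{equation}
(L+b)\Theta\leq(\partial_e\Theta)^2+(m-1)\Theta^2\left(x_1^{-2}+x_2^{-2}\right). \label{theta}
\end{equation}
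The functions $x_3,y_1,y_2$ are constant along $e$. Let
\[
Y=10(1+S)^2-\sum_{\ell=x_3,y_1,y_2}\left(\log\ell+\sqrt\ell\right)\geq4(1+S)^2.
\]
By Step 2,
\[
-(L+b)\left(\log\ell+\sqrt\ell\right)\leq b-b\log\ell-\frac{m}{4\sqrt\ell}.
\]
With \eqref{free}, this gives $(L+b)Y\leq C(m,a)$. So $\chi=y_3-2-Y/R$ satisfies $(L+b)\chi\geq m-2$ for large $R$.

Note that $y_3-2=2x_1-y_2=2x_2-y_1$. Thus $\{\chi>0\}$ has compact closure in $P_R$, and on it
\[
1+S\leq R/4,\qquad|\partial_e\chi|\leq8,\qquad\chi\leq2\min(x_1,x_2).
\]
Let $\kappa>0$ be the minimum of $\Theta/\chi$ on this set. At the minimum point, \eqref{theta} yields $\kappa(m-2)\leq(64+8m)\kappa^2$, so $\kappa\geq1/10$ for large $m$. Hence $W(e,e)\leq10/\chi$ where $\chi>0$, which becomes \eqref{edge} as $R\to\infty$.

The three vectors $\one-e_j$ span $\re^3$. So for each $M$, the matrix $W$ is bounded on $K_M=\{S\leq M,\ \min_jy_j\geq3\}$, uniformly for large $R$.

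Step 4: Proof of \eqref{crude}.

Fix $e\neq0$ and let $\Gamma=W(e,e)$. Let $\Pi$ be the product of those of the seven functions $\ell$ with $\partial_e\ell\neq0$. We have $\|D\Gamma\|^2\leq\|W_e\|^2\Gamma$, and $\Gamma\geq(\partial_ex_j)^2/x_j$ by \eqref{upper}. Then \eqref{second} and \eqref{logs} give $L\log(\Gamma\Pi)\geq-6b$. Using \eqref{upper} once more, the function
\[
h=\log(\Gamma\Pi)+\sum_j\log(1+y_j)-11\log(S+10^4)
\]
satisfies
\[
Lh\geq-9b+\sum_j\frac{m}{(1+y_j)^2}+\frac{11(bS-3m)}{S+10^4}.
\]
For large $m$, the right side is at least $b$ outside $K_M$, for some $M=M(m,a)$. By \eqref{guillemin}, $h$ is bounded above. So for small $\eta>0$, the maximum of $h-\eta\psi$ is attained in $K_M$. Letting $\eta\to0$ and using Step 3, we obtain
\begin{equation}
W(e,e)\leq C(m,a,e)\,(1+S)^{11}/\Pi. \label{direction}
\end{equation}

By \eqref{upper} and \eqref{direction}, $W$ and $H$ are locally bounded in $P$, uniformly in $R$. After normalizing $w$ at $\one$, a subsequence converges smoothly on compact sets as $R\to\infty$, by the Evans-Krylov and Schauder estimates. The limit solves \eqref{soliton} on $P$, and satisfies \eqref{upper}, \eqref{edge}, and \eqref{direction} with $\ell_0=1$.

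At each point of $P$, the functions $\ell$ which are smaller than $1/2$ all belong to one of the triples $\{x_1,x_2,x_3\}$ or $\{y_j,x_k,x_l\}$, with $j,k,l$ distinct. Each triple has independent gradients. Expanding $v$ in the dual basis and applying \eqref{direction} to its three vectors gives \eqref{crude}.
\end{proof}

\end{document}
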